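\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\tw}{{\rm tw}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\cc}[1]{\mathcal{#1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Splitting tangles in graphs with almost no loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that tree-width $(hr)^{1+o(1)}$ forces $h$ disjoint subgraphs of tree-width at least~$r$. Up to a subpolynomial factor this is the bound conjectured by Chekuri and Chuzhoy, whose own bounds were of order $hr^2$ and~$h^3r$. The subgraphs can be found in any given tangle of that order, and we deduce packing--covering duality theorems for tangles and profiles.

We also prove that tree-width $(w\ell)^{1+o(1)}$ forces a path-of-sets system of width~$w$ and length~$\ell$. Both exponents are best possible.
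\end{abstract}

\section{Introduction}

A graph that cannot be taken apart along small separators in a tree-like way must contain something highly connected. Robertson and Seymour~\cite{GMX} made this precise for tangles. Diestel, Eberenz and Erde~\cite{DEE}, building on work of Diestel and Oum~\cite{DO}, did so for profiles and blocks. Their theorems tell us exactly when a graph has {\em one\/} highly connected substructure of a given order. Many applications need several disjoint ones, and so they depend on how efficiently a tangle of large order can be divided into tangles of smaller order.

A complete graph on $k$ vertices splits into $h$ complete graphs on about $k/h$ vertices each. Chekuri and Chuzhoy~\cite{CC13} conjectured that all graphs behave in nearly this way: tree-width~$hr$, times a polylogarithmic factor, should force $h$ disjoint subgraphs of tree-width at least~$r$. They proved this with $\min\{hr^2,h^3r\}$ in place of~$hr$. For fixed~$r$, Cames van Batenburg, Huynh, Joret and Raymond~\cite{CHJR} obtained the optimal order $h\log h$. To our knowledge, no bound close to linear in both parameters was known.

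Our first result is such a bound. For $h,r\ge2$ and a sufficiently large absolute constant~$C$, let
$$F(h,r):=hr\,(\log hr)^C\exp\big(C\sqrt{\log r\,\log\log hr}\,\big)=(hr)^{1+o(1)}.$$

\begin{theorem}\label{t:pack}
Given $h,r\ge2$, every graph $G$ has at least one of the following:
\begin{itemize}\itemsep=0pt
\item $h$ disjoint subgraphs of tree-width at least~$r$;
\item a tree-decomposition of width less than~$F(h,r)$.
\end{itemize}
\end{theorem}

This falls short of the conjecture by the exponential factor in~$F$, which we have not been able to remove. We also make no algorithmic claims.

Disjoint subgraphs are more useful if they are well connected to each other. A {\em path-of-sets system\/} of {\em width\/}~$w$ and {\em length\/}~$\ell$ consists of disjoint connected subgraphs $S_1,\dots,S_\ell$, disjoint $w$-sets $A_i,B_i\subseteq V(S_i)$, and $w$ paths from $B_i$ to~$A_{i+1}$ for each $i<\ell$. All these paths are disjoint and have no inner vertex in any~$S_j$, and any two disjoint subsets of $A_i\cup B_i$ of equal size are joined in~$S_i$ by that many disjoint paths.

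These systems underlie the polynomial grid theorem of Chekuri and Chuzhoy~\cite{CC16}, who obtained them from tree-width $w\ell^{48}$ times a polylogarithmic factor. Chuzhoy~\cite{Chu} lowered the exponent of~$\ell$. We determine the right exponent.

\begin{theorem}\label{t:pos}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that, given $w,\ell\ge1$, every graph $G$ has at least one of the following:
\begin{itemize}\itemsep=0pt
\item a path-of-sets system of width~$w$ and length~$\ell$;
\item a tree-decomposition of width less than $C_\varepsilon(w\ell)^{1+\varepsilon}$.
\end{itemize}
\end{theorem}

We can also prescribe where the subgraphs of Theorem~\ref{t:pack} should lie. A tangle $\tau'$ of a subgraph~$G'$ {\em agrees\/} with a tangle $\tau$ of~$G$ {\em below order\/}~$r$ if $(A\cap V(G'),B\cap V(G'))\in\tau'$ for all $(A,B)\in\tau$ of order less than~$r$.

\begin{theorem}\label{t:tangle}
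Let $h,r\ge2$, and let $\tau$ be a tangle of order at least $4F(h,3r)$ in a graph~$G$. Then $G$ has $h$ disjoint subgraphs, each with an $r$-tangle that agrees with~$\tau$ below order~$r$.
\end{theorem}

Finally, we obtain a duality theorem for packing tangles or profiles.

\begin{theorem}\label{t:EP}
Given $h\ge2$ and $r\ge3$, every graph $G$ has at least one of the following:
\begin{itemize}\itemsep=0pt
\item $h$ disjoint subgraphs, each with an $r$-tangle;
\item a set $X$ of at most $3F(h,2r)\log_2(2h)$ vertices such that $G-X$ has branch-width less than~$r$.
\end{itemize}
The same holds for $r$-profiles and profile-width, and for subgraphs of tree-width at least~$r$ and tree-width.
\end{theorem}

To put this in terms of invariants, let $p_r(G)$ be the largest number of disjoint subgraphs of tree-width at least~$r$. Let $c_r(G)$ be the least number of vertices whose deletion leaves tree-width less than~$r$. As deleting a vertex lowers the tree-width by at most~1, we have

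\begin{corollary}
For $r\ge3$, all graphs satisfy $r\,p_{2r}\le c_r\le\big(r\,(p_r+1)\big)^{1+o(1)}$.\qed
\end{corollary}

Section~\ref{s:back} collects the tools we need. In Section~\ref{s:main} we prove our main technical result, a splitting theorem for linked sets in subcubic graphs. Theorems \ref{t:pack}--\ref{t:EP} are derived from it in Section~\ref{s:apply}. Section~\ref{s:width} discusses their sharpness and some consequences for excluded minors.

Our graphs are finite, and our terminology follows~\cite{Book} and~\cite{DEE}.

\section{Background Material}\label{s:back}

\subsection{Tangles and tree-width}

A {\em $k$-tangle\/} of~$G$ orients each separation of order less than~$k$ as~$(A,B)$, in such a way that no three of the subgraphs~$G[A]$ cover~$G$. For $k\ge3$, a graph has no $k$-tangle exactly if its branch-width is less than~$k$~\cite{GMX}. It has no $k$-profile exactly if its profile-width is less than~$k$~\cite{DEE}. Both widths are at least $\frac23(\tw(G)+1)$ when $\tw(G)\ge2$~\cite{GMX,DEE}.

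A vertex set $Z$ is {\em well-linked\/} if every separation $(A,B)$ has order at least $\min\{|A\cap Z|,|B\cap Z|\}$. In that case $\tw(G)+1\ge|Z|/3$. Conversely, every graph has a well-linked set of size $\Omega(\tw(G)+1)$; see~\cite{Reed}.

\subsection{Linked sets of ports}

From now until the end of Section~\ref{s:chains} we work in a graph of maximum degree at most~3 with at most~$n$ vertices, where $n$ is large. We write $a\lesssim b$ if $a\le b\,(\log n)^{O(1)}$, with an absolute constant in the exponent.

A {\em port\/} of a subgraph~$K$ is an edge outside~$K$ together with an end of it in~$K$. When working inside~$K$ we treat its ports as pendant edges. For a set $T$ of ports and $X\subseteq V(K)$, let $T(X)$ count the ports of~$T$ at~$X$, and let $e(X)$ count the edges of~$K$ leaving~$X$. For $0<\alpha\le1$, call $T$ {\em $\alpha$-linked\/} in~$K$ if
$$e(X)\ge\alpha\min\{T(X),\,|T|-T(X)\}\quad\text{for all }X\subseteq V(K).$$
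If $\alpha=1$ we call $T$ {\em linked}. Subsets of $\alpha$-linked sets are $\alpha$-linked. All ports of an $\alpha$-linked set lie in one component of~$K$, so we may assume that $K$ is connected. If $T$ is $\alpha$-linked, then:
\begin{itemize}\itemsep=0pt
\item[(L1)] Supplies and demands with equal totals, each at most~$M$ at every port of~$T$, can be met by a flow of at most $M/\alpha$ per edge. If $T$ is linked, any two disjoint subsets of equal size can be paired by edge-disjoint paths.
\item[(L2)] $\tw(K)+1\ge\alpha|T|/12$.
\end{itemize}
Here (L1) is the max-flow min-cut theorem. For~(L2), take a part $Z$ of an optimal tree-decomposition such that no component of $K-Z$ has more than half the ports. Either $3|Z|\ge T(Z)\ge|T|/4$, or some union of components has between a quarter and half of the ports and hence $3|Z|\ge\alpha|T|/4$.

When we say that disjoint subgraphs are joined by {\em wires}, to each other or to~$T$, we mean edge-disjoint paths with no inner vertex in these subgraphs. A wire {\em to\/}~$T$ has its last edge in~$T$ and any other edges in~$K$. Since degrees are at most~3, distinct wires have no inner vertex in common.

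We quote two results. The first combines the degree-3 sparsifier of~\cite{CC15} with the path-of-sets theorem of~\cite{CC16} for constant length. The ports are the first edges of the paths leaving the first set of the system.

\begin{theorem}[\cite{CC15,CC16}]\label{t:sparse}
Every graph of tree-width at least~$k$, where $k$ is large, has a subcubic topological minor with $O(k^4)$ vertices in which some subgraph has a linked set of at least $k/(\log k)^{O(1)}$ ports.
\end{theorem}

The second is the cluster-splitting step of Chuzhoy.

\begin{theorem}[\cite{Chu}]\label{t:series}
There is a constant $c>0$ with the following property. Let $A,B$ be disjoint sets of $k\ge1/c$ ports of~$K$ each, with $A\cup B$ linked. Then $K$ has disjoint subgraphs $K',K''$ with sets of ports $A'\subseteq A$ and $B'\subseteq B$, respectively, and a set $E$ of $K'$--$K''$ edges, such that $|A'|=|B'|=|E|\ge ck$, the set $A'\cup E$ is linked in~$K'$, and $B'\cup E$ is linked in~$K''$.
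\end{theorem}

Chuzhoy's sets are $\alpha$-linked for a constant~$\alpha$. The next lemma and Rado's theorem, applied in $K'$ and then in~$K''$, make them linked at the cost of a constant factor. The lemma is an edge version of the tangle matroid of~\cite{GMX}.

\begin{lemma}\label{l:matroid}
If $T$ is $\alpha$-linked in~$K$, there is a matroid on~$T$ whose independent sets are linked, and in which every set $S$ has rank at least $\alpha|S|/4$.
\end{lemma}

\begin{proof}
Put $m=\lceil\alpha|T|/4\rceil$. Let $\rho(S)$ be the minimum of~$m$ and all the numbers $e(X)+|S|-S(X)$ with $T(X)\le|T|/2$. Then $\rho$ is increasing, and $\alpha|S|/4\le\rho(S)\le|S|$.

If $\rho(S),\rho(S')<m$ are attained at $X,X'$, then $T(X),T(X')<|T|/4$. So $X\cup X'$ and $X\cap X'$ are admissible, and they show that $\rho(S\cup S')+\rho(S\cap S')\le\rho(S)+\rho(S')$. If one of the two values is~$m$, this inequality follows from monotonicity. Thus $\rho$ is a matroid rank function. An independent set~$S$ satisfies $e(X)\ge S(X)$ whenever $T(X)\le|T|/2$, so it is linked.
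\end{proof}

\begin{lemma}\label{l:select}
Let $1\le x_1,\dots,x_p\le3n$ be integers. For $j=1,\dots,L$ let $M_j$ be a matroid on a disjoint union of sets $E_{1j},\dots,E_{pj}$, where $|E_{ij}|=x_i$, in which every set $S$ has rank at least~$\beta|S|>0$. Then we can choose an integer $1\le x\le\max x_i$, some $N$ indices~$i$, and $x$ elements of~$E_{ij}$ for each of these~$i$ and each~$j$, so that the chosen elements are independent in each~$M_j$ and $Nx\gtrsim\beta\sum x_i/L$.
\end{lemma}

\begin{proof}
At the cost of a factor $O(\log n)$ we may assume that all $x_i$ equal some~$y$. If $\beta y\ge1$, Rado's theorem lets us keep all indices, with $x=\lfloor\beta y\rfloor$.

Otherwise let $x=1$ and choose greedily. After $N$ steps, at most $N/\beta$ elements are spanned in each~$M_j$. So at most $LN/(\beta y)$ indices~$i$ have some $E_{ij}$ entirely spanned. Hence we do not get stuck before $N\ge\beta yp/(L+1)$.
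\end{proof}

\begin{lemma}\label{l:contract}
Let $T$ be a set of ports of~$K$. Let the multigraph $K^*$ arise by contracting disjoint induced subgraphs of~$K$. Suppose that, in each of these, the edges of~$K$ leaving it and its ports from~$T$ together form an $\alpha$-linked set.
\begin{itemize}\itemsep=0pt
\item[\rm(i)] If $T$ is $\beta$-linked in~$K^*$, it is $\alpha\beta$-linked in~$K$.
\item[\rm(ii)] If $K^*$ has $p$ edge-disjoint paths from some vertex set to~$T$, then $K$ has at least $\alpha p$ such paths from the corresponding set.
\end{itemize}
\end{lemma}

\begin{proof}
Given $X\subseteq V(K)$, obtain $X^*$ by moving each contracted subgraph that $X$ splits to a side with at least half its ports. The number of ports that change sides is at most $1/\alpha$ times the number of cut edges inside these subgraphs. Hence $e(X^*)+|T(X^*)-T(X)|\le e(X)/\alpha$. This gives~(i), and (ii) follows by Menger's theorem.
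\end{proof}

The following lemma and its proof are due to Conforti, Hassin and Ravi~\cite{CHR}.

\begin{lemma}\label{l:reroute}
Let $\cc P$ and $\cc Q$ each be a set of edge-disjoint directed paths, such that the last edge of every $Q\in\cc Q$ is the last edge of a path in~$\cc P$. Then there are distinct paths $P_Q\in\cc P$ and edges $e_Q\in E(Q)\cap E(P_Q)$ with the following property. The graphs formed by $Q$ up to~$e_Q$ and $P_Q$ from~$e_Q$ onwards are edge-disjoint from each other and from all unused paths of~$\cc P$.
\end{lemma}

\begin{proof}
Join $P$ to~$Q$ once for each edge they share. Let $Q$ prefer its earlier edges and $P$ its later edges, and take a stable matching. Every $Q$ is matched, because its last edge is the first choice of some~$P$. Any forbidden common edge would violate stability.
\end{proof}

\subsection{Cuts and expanders}

The next lemma is standard. To prove it, double all edges and split off the vertices outside~$Q$ while preserving local edge-connectivities~\cite{Lov}. This increases no cut, so the cut-counting theorem of Karger and Stein~\cite{KS} applies.

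\begin{lemma}\label{l:count}
Let $Q$ be a set of vertices in a multigraph, no two of which are separated by fewer than $\kappa>0$ edges. For each integer $j\ge1$, the cuts of size at most~$j\kappa$ induce at most $|Q|^{2j}$ bipartitions of~$Q$.\qed
\end{lemma}

A multigraph is a {\em $\beta$-expander\/} if every set $S$ of at most half its vertices is left by at least $\beta|S|$ edges. We use the cut-matching game of Khandekar, Rao and Vazirani in the following form.

\begin{theorem}[\cite{KRV}]\label{t:KRV}
There is an $L_0=O(\log^2n)$ with the following property. Let $N\le n$ be even. Suppose that, for each $j\le L_0$ and each bisection of an $N$-set, a perfect matching across that bisection is given. Then one can choose a bisection for each~$j$ so that the $L_0$ corresponding matchings form a $\frac12$-expander.
\end{theorem}

\begin{lemma}\label{l:prune}
After deleting at most $N/40$ edges from a $\frac12$-expander on $N$ vertices, what remains contains a $\frac14$-expander on at least $0.9N$ vertices.
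\end{lemma}

\begin{proof}
Let $S$ be a maximal set of at most $N/2$ vertices that is left by at most $|S|/4$ remaining edges. Then $|S|\le N/10$. Delete~$S$. If some $S'$ now violates the expansion, then $N/2<|S\cup S'|\le0.55N$ by the choice of~$S$. Originally $S\cup S'$ was left by at most $0.55N/4+N/40<0.45N/2$ edges, a contradiction.
\end{proof}

Chuzhoy and Nimavat~\cite{CN}, sharpening a theorem of Kleinberg and Rubinfeld~\cite{KR}, proved the following for an absolute constant~$c'$ and all $0<\beta<1$. Every $\beta$-expander on $N$ vertices with maximum degree at most~$d$ contains as a minor every graph with at most $(\beta/d)^{c'}N/(c'\log N)$ vertices and edges. We apply this to disjoint unions of cubic graphs whose tree-width is linear in their order, and use single vertices when $N/h$ is too small for this.

\begin{lemma}\label{l:exp}
Let $\Gamma$ be a $\frac14$-expander on $N\le n$ vertices with maximum degree at most~$L_0$, and let $1\le h\le N$. Then $\Gamma$ has $h$ disjoint subgraphs, each with a well-linked set of size $\gtrsim N/h$.\qed
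\end{lemma}

\section{A splitting theorem for linked sets}\label{s:main}

Let $T$ be a set of ports of~$K$. An {\em $(h,r)$-splitting\/} of~$(K,T)$ consists of $h$ disjoint subgraphs of~$K$ joined to~$T$ by wires, at least $r$ from each, such that the ports of these wires at each subgraph are linked in it.

\begin{theorem}\label{t:main}
There is a $\Lambda=(\log n)^{O(1)}$ such that the following holds with $\Psi(r):=\Lambda^{24}\exp(9\sqrt{\log r\log\Lambda}\,)$. If $T$ is linked in~$K$ and $|T|\ge hr\,\Psi(r)$, then $(K,T)$ has an $(h,r)$-splitting.
\end{theorem}

As in~\cite{CC13,CC16}, we begin by cutting $K$ into cells with well-linked boundaries. The difficult case is that these cells are small and form an expander. Splitting this expander at random into $h$ parts would waste all but a $1/h$ fraction of its edges.

Instead we split it into only polylogarithmically many hubs, and we embed a new expander using one hub per round of the cut-matching game. This device goes back to Rao and Zhou~\cite{RZ}. If the paths we find run in thick bundles, we obtain a thickened expander of small degree, which is easy to split. If they scatter, we use the scattering to attach much smaller cells to the hubs, and we start again. This descent is the main new idea.

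We fix some parameters. With a small absolute constant $c_0>0$, let
$$L^*=L_0+\lceil\log n\rceil+2,\quad \varphi=\frac{c_0}{\log n},\quad \delta=\frac{\varphi^3}{L^*\log^2n},\quad \eta=\frac\delta{10\log n},\quad \alpha=\frac\eta8.$$
Note that $(1+\eta)n^\eta\le1+\delta$.

\subsection{Cells and webs}

Let $K$ be connected, let $T$ be a linked set of $k$ ports of~$K$, and let $3\le U\le k/3$. For $X\subseteq V(K)$ put $d(X)=e(X)+T(X)$. Among the partitions of~$V(K)$ into sets~$v$ with $d(v)\le U$, choose one that minimises $\sum d(v)^{1+\eta}$. Call its classes the {\em cells at scale\/}~$U$, and identify them with the subgraphs they induce.

For a set $Y$ of cells write $d(Y)=d(\bigcup Y)$ and $\vol(Y)=\sum_{v\in Y}d(v)$. A cell $v$ is {\em small\/} if $d(v)\le U/2$, and {\em large\/} otherwise.

\begin{lemma}\label{l:cells}
\begin{itemize}\itemsep=0pt
\item[\rm(i)] The $d(v)$ ports of each cell~$v$ are $\alpha$-linked in it.
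\item[\rm(ii)] If $Y$ is a set of cells with $d(Y)\le U$, then $\vol(Y)\le(1+\delta)d(Y)$.
\item[\rm(iii)] Two small cells $u,v$ are joined by at most $\delta\min\{d(u),d(v)\}$ edges.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose $v$ splits into parts with $a\le b$ ports and $e<\alpha a$ edges between them. Put $d=a+b$. Then $a+e\le2d/3$ and $b+e\le d$. As $(2/3)^\eta\le1-\eta/3$,
$$(a+e)^{1+\eta}+(b+e)^{1+\eta}\le d^\eta(d+2e-a\eta/3)<d^{1+\eta}.$$
This contradicts the choice of the partition.

(ii) We could have merged~$Y$, so $\vol(Y)\le\sum_{v\in Y}d(v)^{1+\eta}\le d(Y)^{1+\eta}$.

(iii) Let $w$ edges join $u$ and~$v$. We could have merged them, so
$$d(u)\le\big(d(v)+d(u)-2w\big)^{1+\eta}-d(v)^{1+\eta}\le(1+\delta)\big(d(u)-2w\big).$$
Hence $w\le\delta d(u)$, and likewise $w\le\delta d(v)$.
\end{proof}

A {\em web\/} is a non-empty set $Y$ of small cells together with a bipartite multigraph~$B$ on~$Y$, made of edges of~$K$, with two properties. Every $v\in Y$ has degree $d_B(v)\ge\varphi d(v)$, and every $S\subseteq Y$ is left by at least $\varphi\min\{\vol(S),\vol(Y\setminus S)\}$ edges of~$B$. Since $d(Y)\le(1-\varphi)\vol(Y)$ and $\delta<\varphi$, Lemma~\ref{l:cells}\,(ii) shows that every web has $\vol(Y)>U$.

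\begin{lemma}\label{l:web}
Every non-empty set $R$ of small cells with at least $\vol(R)/100$ edges between them contains a web.
\end{lemma}

\begin{proof}
Keep a bipartite multigraph with at least half of these edges, and let $\|Y\|$ be the number of its edges inside a set $Y\subseteq R$. Put $\theta=1/\log n$, and choose $Y$ to maximise $\|Y\|/\vol(Y)^{1+\theta}$. As $\vol(R)\le3n$, the ratio $\zeta=\|Y\|/\vol(Y)$ is at least a positive constant.

If $\vol(S)\le\vol(Y)/2$, then $\|S\|\le2^{-\theta}\zeta\,\vol(S)$ and $\|Y\setminus S\|\le\zeta\,\vol(Y\setminus S)$. So at least $(1-2^{-\theta})\zeta\,\vol(S)$ edges join $S$ to~$Y\setminus S$. This gives the second property. It also gives the first if $c_0$ is small enough, because $\vol(Y-v)\ge\|Y\|\ge\zeta d(v)$.
\end{proof}

A {\em site\/} is a large cell or a web. We next show that $T$ can be routed to sites in large portions.

\begin{lemma}\label{l:sites}
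There are disjoint sites joined to~$T$ by $\gtrsim k$ wires in total, with $\gtrsim U$ wires starting at each site.
\end{lemma}

\begin{proof}
Take a maximal family of disjoint sites. Let $K^*$ arise by contracting these sites and all other cells. We claim that $K^*$ has at least $k/100$ edge-disjoint paths from the sites to~$T$.

If not, some set $Y$ of cells contains all the sites and has $d(Y)<k/100$. The set $R$ of the other cells contains no large cell and no web. If $e$ edges join distinct cells of~$R$, Lemma~\ref{l:web} gives $100e\le\vol(R)\le2e+1.01k$, so $e<k/90$. Each cell of~$R$, and also~$\bigcup Y$, has at most $k/3$ ports from~$T$. Some union of these sets therefore has between $k/3$ and $2k/3$ of them. It is left by fewer than $k/100+k/90$ edges of~$K$, which contradicts the linkedness of~$T$. This proves the claim. Fix such a set of paths.

Let the ports of~$T$ lead to a new vertex~$z$. By Lemma~\ref{l:cells}\,(ii), every set $Y$ of cells containing a site has $d(Y)\ge U/4$. So Lemma~\ref{l:count} applies to the sites and~$z$, with $\kappa=U/4$. The sets $X\subseteq V(K^*)$ with $d(X)<k/200$ thus induce at most $n^{O(k/U)}$ sets of sites. Each such~$X$ contains the first vertices of fewer than half our paths.

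Sample $p$ of the paths independently and uniformly, and keep only their sites. They all lie in a given such~$X$ with probability at most~$2^{-p}$. For a suitable $p=O((k/U)\log n)$, some sample therefore lies in no such~$X$. Its sites have at least $k/200$ edge-disjoint paths to~$T$ in~$K^*$.

By Lemma~\ref{l:contract}\,(i), the ports of any web are $\alpha\varphi$-linked in it. By Lemma~\ref{l:contract}\,(ii), then, $K$ has $\gtrsim k$ edge-disjoint paths from the kept sites to~$T$. Let each start at its last vertex in a kept site. Finally, discard the sites that have fewer than half the average number of these wires.
\end{proof}

Webs can be divided into well-connected layers. Given a colouring of the cells of a web $(Y,B)$, the {\em layer\/} of a colour is the union of its cells and the edges of~$B$ between them.

\begin{lemma}\label{l:colour}
Colour the cells of a web $(Y,B)$ independently and uniformly, using at most $L^*$ colours. With probability $1-n^{-\omega(1)}$, every colour satisfies:
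\begin{itemize}\itemsep=0pt
\item[\rm(i)] The ports of its cells that are not edges of its layer form a $\beta$-linked set in the layer, where $\beta\gtrsim1$.
\item[\rm(ii)] For every integer $1\le m\le\vol(Y)$ there are cells $v$ of this colour and integers $1\le x_v\le U$ with $m\lesssim\sum x_v\le m$, such that each $v$ sends at least $x_v$ edges of~$B$ to every other layer.
\end{itemize}
\end{lemma}

\begin{proof}
Let $1/q$ be the number of colours, and let $w_{uv}$ be the number of $u$--$v$ edges in~$B$. By Lemma~\ref{l:cells}\,(iii) we have $w_{uv}\le(\delta/\varphi)d_B(u)$. By Chernoff's bound we may thus assume that every cell~$v$ sends between $qd_B(v)/2$ and $2qd_B(v)$ edges of~$B$ to each colour. The degrees of the cells of any one colour then sum to at least $q\varphi\,\vol(Y)/2$. For~(ii), take $x_v=\lceil qd_B(v)/2\rceil$, and decrease or omit these numbers until their sum is at most~$m$.

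For~(i), let $P,Q$ be the sides of~$B$. The {\em gap\/} of~$B$ is the largest $\gamma$ such that all $f\colon P\to\mathbb R$ satisfy
$$\sum_{v\in Q}\,\min_t\sum_{u\in P}w_{uv}(f(u)-t)^2\ \ge\ \gamma\,\min_t\sum_{u\in P}d_B(u)(f(u)-t)^2.$$
It equals $1-\sigma^2$, where $\sigma$ is the second singular value of the normalised biadjacency matrix, so it is symmetric in $P$ and~$Q$. By Cheeger's inequality, the conductance~$\Phi$ satisfies $\Phi^2/2\le\gamma\le4\Phi$. In particular, $\gamma\ge\varphi^2/2$.

Consider the functions $f$ of mean zero, where means and norms are weighted by~$d_B$. On this space each term of the outer sum on the left is a positive semidefinite form of norm at most~$\delta/\varphi$. Keep only the vertices of~$Q$ that have the given colour. By the matrix Chernoff bound~\cite{Tropp}, the remaining sum has least eigenvalue at least $q\gamma/2$, except with probability $n\exp(-q\gamma\varphi/8\delta)=n^{-\omega(1)}$. The new degrees on~$P$ are at most $2qd_B$, so the new gap is at least~$\gamma/4$.

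The degrees of the kept vertices of~$Q$ have not changed, so we can repeat the argument with the sides exchanged. The cells of our colour thus induce a multigraph with gap at least~$\gamma/16$, and hence with conductance~$\gtrsim1$. In it, every $v$ has degree at least $q\varphi d(v)/2$. Now (i) follows from Lemma~\ref{l:contract}\,(i).
\end{proof}

\subsection{Frames}

A {\em frame\/} in $(K,T)$ consists of disjoint subgraphs of~$K$, namely {\em hubs\/} $H_1,\dots,H_L$ and $N$ {\em terminals}, together with wires. Every terminal has $x$ wires to each hub and $x$ wires to~$T$. At each hub the ports of the wires are linked, and at each terminal they are $\alpha$-linked. We call $x$ the {\em thickness\/} of the frame and $Nx$ its {\em weight}. We always assume that $L\le L^*-2$.

We shall find wires using the following well-known fact. Given a set of source ports and a set of target ports of a graph, the sets of sources that can be joined to the targets by edge-disjoint paths form a matroid, a {\em gammoid}. If each source can send one unit to the targets in a flow of at most $M\ge1$ per edge, then every set $S$ of sources has rank at least~$|S|/M$.

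\begin{lemma}\label{l:first}
Let $Y$ be a web at scale~$U$ with $m\ge1$ wires to~$T$, and let $L\le L^*-2$. Then $Y$ and these wires contain a frame with $L$ hubs, thickness at most~$U$ and weight~$\gtrsim m$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:colour} with $L+2$ colours. Name them $0,\dots,L$ and~$*$, so that at least $m/(L+2)$ of the wires start in layer~0. As $m\le\vol(Y)$, we can choose cells $v$ of colour~$*$ as in Lemma~\ref{l:colour}\,(ii), each with $x_v$ edges to every other layer.

For $j\ge1$, let $H_j$ be layer~$j$, and let $M_j$ be the matroid of Lemma~\ref{l:matroid} on the chosen edges to~$H_j$. Let $M_0$ be the gammoid on the chosen edges to layer~0, whose targets are the wires from that layer to~$T$. By~(L1), these edges can send one unit each to the targets with flow $\lesssim1$ per edge. So in all our matroids every set $S$ has rank~$\gtrsim|S|$. Lemma~\ref{l:select} now provides the terminals and their wires.
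\end{proof}

A {\em route\/} through a hub is a path between two terminals that consists of two wires and a path in that hub. Call a frame {\em $\lambda$-scattered\/} if there are disjoint sets $\cc A,\cc B$ of terminals and at least $Nx/(60L_0)$ edge-disjoint $\cc A$--$\cc B$ routes through one hub, such that fewer than $x/\lambda$ of them join any given pair of terminals.

\begin{lemma}\label{l:descent}
There is a $\Lambda_0\lesssim1$ such that the following holds for all $\lambda\ge\Lambda_0$. Every $\lambda$-scattered frame with $L$ hubs, thickness~$x$ and weight~$Nx$ contains a frame with $L-1$ hubs, thickness at most $\Lambda_0x/\lambda$ and weight~$\gtrsim Nx$.
\end{lemma}

\begin{proof}
We may assume that the routes pass through~$H_L$. Put $\mu=x/\lambda$; then $\mu>1$. Each terminal is an end of at most $x$ routes, so $\gtrsim N$ terminals in~$\cc A$ start $\gtrsim x$ routes each. By Lemma~\ref{l:matroid}, each of these terminals has a linked set of $\gtrsim x$ ports at which routes start.

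Apply Lemma~\ref{l:sites} to each such terminal and linked set, at scale $U'=\Lambda_1\mu$. We choose $3\le\Lambda_1\lesssim1$ so large that every site obtains at least $(L^*\log n)^4\mu$ wires. We then choose $\Lambda_0\ge\Lambda_1$ so large that $U'$ is at most a third of the size of each linked set.

Extend the wires so obtained along their routes to~$\cc B$, and call the resulting paths {\em long wires}. There are $\gtrsim Nx$ of them. Each terminal in~$\cc B$ receives at most $x$ long wires, and fewer than~$\mu$ from any one site. Call a cell {\em heavy\/} if at least $\mu'=L^*(\log n)^2\mu$ long wires start in it. Sites that consist of a single cell are heavy.

Colour the terminals in~$\cc B$ independently and uniformly with $0,\dots,L-1$. Give each long wire the colour of its end in~$\cc B$. We now define {\em candidate\/} cells~$v$, each with $x_v\le U'$ ports of every colour, so that $\sum x_v\gtrsim Nx$.

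Suppose first that at least half the long wires start in heavy cells. By Chernoff's bound we may assume that, at every heavy cell, each colour has at least a $1/(2L)$ fraction of the long wires. The candidates are the heavy cells, and their ports are first edges of long wires, equally many of each colour.

Otherwise, keep only the sites at which at least a quarter of the long wires start in cells that are not heavy. These sites are webs, and together they have at least a quarter of all long wires. Colour their cells at random with $0,\dots,L-1$ and~$*$. Consider one such web, with $m$ long wires, and recall that $m\ge(L^*\log n)^2\mu'$. By Chernoff's bound for the colouring of~$\cc B$, at least $m/(8L)$ long wires of each colour~$j$ start in cells that are not heavy. By Chernoff's bound for the colouring of the cells, at least $m/(16L(L+1))$ of these start in layer~$j$. Both statements fail with probability~$n^{-\omega(1)}$, so we may assume that they and Lemma~\ref{l:colour} hold for all our webs. The candidates in this web are the cells of colour~$*$ given by Lemma~\ref{l:colour}\,(ii) for this~$m$. The ports of colour~$j$ at a candidate~$v$ are $x_v$ edges to layer~$j$.

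In either case, let $R_j$ be the union of
\begin{itemize}\itemsep=0pt
\item the candidates' ports of colour~$j$, and the layers of colour~$j$, if any;
\item the long wires of colour~$j$ that start with these ports or in these layers;
\item the terminals of colour~$j$ in~$\cc B$, with their wires to~$H_j$, or to~$T$ if $j=0$.
\end{itemize}
The graphs $R_0,\dots,R_{L-1}$ are edge-disjoint. They meet the candidates and the hubs $H_1,\dots,H_{L-1}$ only in ports.

Every candidate port of colour~$j$ can send one unit through~$R_j$ to~$H_j$, or to~$T$ if $j=0$, with total flow $\lesssim1$ per edge. Indeed, in a layer we use~(L1) to spread at most $m$ units evenly over its $\gtrsim m$ long wires of colour~$j$. In both cases, then, each long wire carries~$\lesssim1$. In a terminal of~$\cc B$ we use~(L1) to spread the flow from at most $x$ long wires evenly over its $x$ outgoing wires.

So in the gammoid defined by~$R_j$, every set $S$ has rank~$\gtrsim|S|$. Lemma~\ref{l:select} yields a frame with hubs $H_1,\dots,H_{L-1}$ whose terminals are candidates. Its weight is $\gtrsim Nx$ and its thickness is at most~$U'$. At each hub it uses a subset of the old ports, which is linked. At each terminal its ports are $\alpha$-linked by Lemma~\ref{l:cells}\,(i).
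\end{proof}

\begin{lemma}\label{l:thick}
Let $\lambda\ge1$ and $1\le h\le\lceil N/2\rceil$. A frame with at least $L_0$ hubs, $N$ terminals and thickness~$x$ that is not $\lambda$-scattered contains an $(h,r)$-splitting with $r\gtrsim Nx/(h\lambda)$.
\end{lemma}

\begin{proof}
For $N=1$, apply Lemma~\ref{l:matroid} to the terminal. Otherwise keep $N'=2\lfloor N/2\rfloor\ge2N/3$ terminals.

Consider a bisection of these and a hub~$H_j$ with $j\le L_0$. By~(L1), the wires from the two halves can be paired in~$H_j$. The resulting routes form an $x$-regular bipartite multigraph with at least $Nx/3$ edges. Call an edge {\em thin\/} if its multiplicity is less than~$x/\lambda$. Since the frame is not $\lambda$-scattered, at most a $1/(20L_0)$ fraction of the edges are thin. The multigraph splits into perfect matchings, so one of these has at most $N'/(40L_0)$ thin edges.

By Theorem~\ref{t:KRV}, some choice of one such matching per hub is a $\frac12$-expander. Delete its thin edges and apply Lemma~\ref{l:prune}. We obtain a $\frac14$-expander~$\Gamma$ on at least $N/2$ terminals, with maximum degree at most~$L_0$. Each edge of~$\Gamma$ is represented by $y=\lceil x/\lambda\rceil$ routes, and all these routes are edge-disjoint.

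By Lemma~\ref{l:exp}, $\Gamma$ has disjoint subgraphs $\Gamma_1,\dots,\Gamma_h$ with well-linked sets $Z_i$ of size $\gtrsim N/h$. Let $K_i$ be the union of the terminals and routes representing~$\Gamma_i$. The $K_i$ are disjoint, since edge-disjoint routes share no inner vertices. At each terminal in~$Z_i$ choose $y$ wires to~$T$. Their ports are linked in the multigraph obtained from~$K_i$ by contracting its terminals. By Lemma~\ref{l:contract}\,(i) they are $\alpha$-linked in~$K_i$. By Lemma~\ref{l:matroid}, $\gtrsim yN/h$ of them are linked.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\Lambda\ge\Lambda_0$ be a power of $\log n$ that exceeds all the factors hidden in Lemmas \ref{l:sites} and \ref{l:first}--\ref{l:thick}, as well as~$4/\alpha$. Define $U$, $t$ and~$\lambda$ by
$$\sqrt{\log U}=\sqrt{\log r}+4\sqrt{\log\Lambda},\qquad t=\Big\lceil\sqrt{\log U/\log\Lambda}\,\Big\rceil,\qquad\lambda=\Lambda U^{1/t}.$$
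Taking logarithms, one checks that
\begin{equation}\label{e:num}
U^{1-1/t}\ge r\Lambda^{t+4}\qquad\text{and}\qquad U\Lambda^{t+3}\le r\,\Psi(r).
\end{equation}
In particular $3\le U\le|T|/3\le n$, and so $t\le\lceil\log n\rceil$.

Apply Lemma~\ref{l:sites} at scale~$U$, and consider a site with $m\ge U/\Lambda$ wires. We claim that the site and its wires contain an $(h',r)$-splitting, where $h'=\lceil m/(2U\Lambda^{t+1})\rceil$. For a large cell we have $m\le U$ and $h'=1$, and the claim follows from Lemma~\ref{l:matroid}.

For a web, take the frame of Lemma~\ref{l:first} with $L_0+t$ hubs. Apply Lemma~\ref{l:descent} for as long as the current frame is $\lambda$-scattered. Each application divides the thickness by at least~$U^{1/t}$, and a frame of thickness~1 is not $\lambda$-scattered. So there are at most $t$ applications.

The final frame has at least $L_0$ hubs, thickness $x\le U$, and weight $Nx\ge m/\Lambda^{t+1}$. Hence $h'\le\lceil N/2\rceil$. Note also that $m/h'\ge U/\Lambda$. Lemma~\ref{l:thick} gives $h'$ subgraphs with at least
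$$\frac{Nx}{\Lambda h'\lambda}\ \ge\ \frac{U^{1-1/t}}{\Lambda^{t+4}}\ \ge\ r$$
wires each. This proves the claim.

The splittings from the different sites combine to one with at least $|T|/(2U\Lambda^{t+2})$ subgraphs. By~\eqref{e:num}, this number is at least~$h$.
\end{proof}

\section{Duality for paths of sets, tangles, and profiles}\label{s:apply}

\subsection{Disjoint subgraphs and paths of sets}\label{s:chains}

\begin{proof}[Proof of Theorem~\ref{t:pack}]
Suppose $\tw(G)\ge k=F(h,r)$. By Theorem~\ref{t:sparse} we may pass to a subcubic graph with $n=O(k^4)$ in which some subgraph has a linked set of $\gtrsim k$ ports. Here $\log n=O(C\log hr)$, so $\log\Lambda=O(\log C\cdot\log\log hr)$. If $C$ is large enough, the linked set therefore has size at least $hr'\Psi(r')$, where $r'=12(r+1)$. Theorem~\ref{t:main} gives an $(h,r')$-splitting. By~(L2), its subgraphs have tree-width at least~$r$.
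\end{proof}

To arrange subgraphs in a row we apply Theorem~\ref{t:main} recursively, with relatively few parts in each step. Joining these parts wastes a power of their number, but this waste does not accumulate from one step to the next.

An {\em $(\ell,w,W)$-chain\/} in $(K,T)$ consists of disjoint subgraphs $S_1,\dots,S_\ell$ of~$K$ together with wires. There are $w$ wires from $S_i$ to~$S_{i+1}$ for each $i<\ell$. There are also two disjoint sets of $W$ wires to~$T$, the {\em tails}, one starting at~$S_1$ and one at~$S_\ell$. At each~$S_i$, the ports of all these wires are linked.

\begin{lemma}\label{l:chain}
There is an integer $b\ge1$ with the following property. Let $s\ge2$ be a power of~2, and let $W\ge8s^2w$ be even. Suppose that every subgraph with a linked set of at least $r$ ports has an $(\ell,w,W)$-chain. If $T$ is linked in~$K$ and $|T|\ge\max\{bsr\,\Psi(r),\,s^bW\}$, then $(K,T)$ has an $(s\ell,w,W/2)$-chain.
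\end{lemma}

\begin{proof}
Apply Theorem~\ref{t:series} to $K$ and two halves of~$T$, and then again to one of the two resulting subgraphs. We obtain a row $K',C_0,K''$ of disjoint subgraphs. There are $\Omega(|T|)$ edges between consecutive ones, $K''$ has $\Omega(|T|)$ ports in~$T$, and in each subgraph all these edges and ports are linked.

We can double the length of such a row by applying Theorem~\ref{t:series} first to its odd members and then to its even members. This costs a constant factor in the numbers of edges. Doing this $\log_2s$ times within~$K''$, we replace $K''$ by a row $C_1,\dots,C_s$ that leads from $C_0$ to~$T$. If $b$ is large, at least $2sW$ edges remain at each stage of this row.

By Theorem~\ref{t:main}, $K'$ has an $(s,r)$-splitting with respect to its edges to~$C_0$. Find an $(\ell,w,W)$-chain in each of its subgraphs. Extend the tails along the wires of the splitting, and then by~(L1) through $C_0,\dots,C_s$ to~$T$. We now have $s$ chains in~$(K,T)$, whose subgraphs are disjoint and whose wires are edge-disjoint.

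Start with one of them as the current chain. In step $i=1,\dots,s-1$ we attach another, as follows. Call the remaining wires in the two tails of the current chain {\em red}, and those in the tails of the unused chains {\em blue}. For this step only, truncate them at their last vertices in~$C_i$, and direct them towards their chains.

Follow $4sw$ red and $4sw$ blue wires from their chains to their first vertices in~$C_i$, and pair them there by~(L1). This gives $4sw$ edge-disjoint paths from the current chain to unused chains. Reroute these by Lemma~\ref{l:reroute}, with the blue wires as~$\cc P$. Then reverse them and reroute again, with the red wires as~$\cc P$. Each resulting path starts with a port of a blue wire and ends with a port of a red wire. The second rerouting adds only red edges. So the paths are edge-disjoint from all but $4sw$ red and $4sw$ blue wires, which we discard.

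Some $w$ of the paths join the same red tail to the same blue tail. We use them to concatenate the two chains, and we discard those two tails. These $w$ paths avoid $C_{i+1},\dots,C_s$ and are edge-disjoint from all the wires that remain, so later steps do not interfere with them.

A tail that is still present has lost at most $4s^2w\le W/2$ wires. Hence every step is possible, and the final two tails have at least $W/2$ wires each. At each subgraph of a chain we have only discarded ports, so the remaining ports are linked.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pos}]
Suppose $\tw(G)\ge k=C_\varepsilon(w\ell)^{1+\varepsilon}$, and apply Theorem~\ref{t:sparse}. We get a linked set of $k^{1-o(1)}$ ports, with $n=O(k^4)$.

Let $J=\lceil2(b+2)/\varepsilon\rceil$, and let $s$ be the power of~2 with $\ell^{1/J}<s\le2\ell^{1/J}$. Put
$$W=2^{J+3}s^2w\qquad\text{and}\qquad r_j=s^bW\,\lceil bs\Psi(3n)\rceil^j.$$
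Any subgraph with a linked set of at least $r_0$ ports is itself a $(1,w,W)$-chain. By Lemma~\ref{l:chain} and induction, $r_j$ linked ports yield an $(s^j,w,W/2^j)$-chain for all $j\le J$. Since $r_J\le w\ell^{1+\varepsilon/2}k^{o(1)}$, our linked set is large enough if $C_\varepsilon$ is. So we obtain a chain of length at least~$\ell$.

In a subcubic graph, the ports of a linked set of size at least~5 lie at distinct vertices. Edge-disjoint paths between distinct ports are vertex-disjoint. Hence the first $\ell$ subgraphs of our chain form a path-of-sets system of width~$w$. It survives subdivision, so $G$ has one too.
\end{proof}

\subsection{Tangles and profiles}

We now return to graphs of arbitrary degrees.

\begin{proof}[Proof of Theorem~\ref{t:tangle}]
Let $k$ be the order of~$\tau$, and let $Z$ be a basis of its matroid~\cite[Section~12]{GMX}. Thus $|Z|=k$, and $|A\cap Z|\le|A\cap B|$ for all $(A,B)\in\tau$. In particular, $Z$ is well-linked.

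Let $G'$ be an edge-minimal spanning subgraph of~$G$ in which $Z$ is well-linked. By Theorem~\ref{t:pack}, $G'$ has $h$ disjoint subgraphs of tree-width at least~$3r$. Each has a $2r$-tangle, which lifts to a $2r$-tangle of~$G'$. So it suffices to show that every $2r$-tangle $\tau'$ of~$G'$ agrees with~$\tau$ below order~$r$.

Suppose that $(B,A)\in\tau$ has order less than~$r$ but $(A,B)\in\tau'$. Then $|B\cap Z|<r$. So $(A\cup Z,B)$ has order at most $2r-2$, and it lies in~$\tau'$. Now choose $(A,B)\in\tau'$ anew, with $Z\subseteq A$, of least order, and subject to this maximal.

Pick $u\in B\setminus A$. If $u$ had no neighbour in $B\setminus A$, then $(A+u,B-u)$ would lie in~$\tau'$, since the subgraphs induced by $A$, $B-u$ and $(A\cap B)+u$ cover~$G'$. This would contradict maximality, so $G'$ has an edge $uv$ inside $B\setminus A$.

By the choice of~$G'$, the graph $G'-uv$ has a separation $(X,Y)$ of order less than $\min\{|X\cap Z|,|Y\cap Z|\}$, say with $u\in X\setminus Y$ and $v\in Y\setminus X$. Now $(X\cap A,Y\cup B)$ is a separation of~$G'$. As $Z\subseteq A$ is well-linked, its order exceeds that of~$(X,Y)$. By submodularity, $(X\cup A,Y\cap B)$ has smaller order than~$(A,B)$.

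Hence $(X\cup A,(Y\cap B)+u)$ is a separation of~$G'$ of order at most $|A\cap B|$, and it is strictly greater than~$(A,B)$. Its inverse therefore lies in~$\tau'$. Likewise $((X\cap B)+v,Y\cup A)\in\tau'$. But the subgraphs induced by $A$, $(Y\cap B)+u$ and $(X\cap B)+v$ cover~$G'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:EP}]
We use the usual halving argument, as in~\cite{CC13}. Call a connected graph {\em good\/} if it has an $r$-tangle, an $r$-profile, or tree-width at least~$r$, according to the version considered. A graph without a good subgraph has width less than~$r$ in the corresponding sense. Every graph of tree-width at least~$2r$ has a good component.

Put $M=F(h,2r)/h$. Let $p<h$ be the largest number of disjoint good subgraphs of~$G$. We may assume that $p\ge1$, and we show by induction that $3Mp\log_2(2p)$ vertices suffice to meet all good subgraphs.

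By Theorem~\ref{t:pack}, $G$ has a tree-decomposition with parts of size at most $F(p+1,2r)+1\le3Mp$. Direct an edge of the tree towards a side if that side, without the separator, has more than $p/2$ disjoint good subgraphs. Delete the part at a sink. Each remaining component has at most $p/2$ disjoint good subgraphs, and these numbers sum to at most~$p$. By induction, $3Mp\log_2p$ further vertices suffice.
\end{proof}

\section{Width parameters and excluded minors}\label{s:width}

The exponents in our theorems cannot be lowered. The complete graph on $hr$ vertices has tree-width $hr-1$, but it has no $h$ disjoint subgraphs of tree-width~$r$. The complete graph on $w\ell$ vertices is too small to contain a path-of-sets system of width~$w$ and length~$\ell$. By the inequalities in Section~\ref{s:back} and their converses~\cite{GMX,DEE}, Theorems \ref{t:pack} and~\ref{t:pos} remain true and sharp in this sense for branch-width and profile-width.

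The parts need not have equal width. For a planar graph~$H$, let $f(H)$ be the least integer $k\ge2$ such that every graph of tree-width at least~$k$ has an $H$~minor.

\begin{corollary}
Let $r_1,\dots,r_h\ge2$ have sum~$s$. Then tree-width $s^{1+o(1)}$ forces disjoint subgraphs $G_1,\dots,G_h$ with $\tw(G_i)\ge r_i$. In particular, if $H$ is the disjoint union of planar graphs $H_1,\dots,H_h$, then
$$f(H)\le\big(f(H_1)+\dots+f(H_h)\big)^{1+o(1)}.$$
\end{corollary}

\begin{proof}
At most $2s/2^j$ of the $r_i$ satisfy $2^{j-1}<r_i\le2^j$. By Theorem~\ref{t:pack}, tree-width $s^{1+o(1)}$ suffices for any one such class. There are $O(\log s)$ classes, so another application provides disjoint subgraphs of that tree-width, one for each class.
\end{proof}

Theorem~\ref{t:pos} can be substituted into any existence proof that starts from a path-of-sets system. For example, such a system of width and length $O(g^2)$ contains a $g\times g$ grid minor~\cite{CC16}. Hence tree-width $g^{4+o(1)}$ forces this grid, which may be compared with the exponent~6 of Hajiaghayi~\cite{Haj}.

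It remains open whether the exponential factor in~$F$ is needed. In our proof it has a single source: each application of Lemma~\ref{l:descent} costs a polylogarithmic factor in weight, and these costs multiply.

\end{document}
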